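\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{citedThm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\CP}[1]{\mathbf{CP}^{#1}}
\newcommand{\ol}[1]{\overline{#1}}

\begin{document}

\title{Lakes of Wada for holomorphic maps of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fatou asked whether a rational map with more than two Fatou components can have two components with the same boundary. We answer the corresponding question for holomorphic maps of $\CP{k}$ in every dimension $k\geq 2$. There is a map of degree two with infinitely many Fatou components, each of which has the entire Julia set as its boundary. We also determine which finite configurations occur: every permutation of a nonempty finite set is the action of some map on the set of all its Fatou components. In particular, the number of Fatou components is unrestricted, and no bound depending on $k$ holds for the number of completely invariant ones.
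\end{abstract}

\maketitle

\section{Overview}

A rational map of the sphere has $0$, $1$, $2$, or infinitely many Fatou components, and at most two are completely invariant (\cite{beardon}, Section 5.6). Fatou asked whether two components can have the same boundary when there are more than two in all \cite{fatou}. Full basins of attraction always share a boundary, but they are usually disconnected.

Components with a common boundary---Lakes of Wada---are known to occur for transcendental entire functions \cite{mrw} and for H\'enon automorphisms of $\CC^2$, whose basins are connected by invertibility. (See \cite{bs}, \cite{ho}.) The direct generalization of a rational map is a holomorphic map of $\CP{k}$. Such a map can have infinitely many attracting cycles (\cite{buzzard}, \cite{gavosto}). This fact alone does not say how the basins break into components, or what the boundaries of those components are.

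For each $k\geq 2$, we construct a quadratic map of $\CP{k}$ with infinitely many Fatou components that are each bounded by the whole Julia set. We also construct maps with exactly $m$ Fatou components, for any $m\geq 1$, on which the map acts by a prescribed permutation. To our knowledge, neither kind of example was known. Fatou's original question in dimension one is not settled here.

The argument has three parts:
\begin{enumerate}
\item a way to extend a map along a flag of linear spaces so that the complement of a trapping region is under control
\item a criterion for a Fatou component to have the Julia set as its boundary
\item two constructions that meet the criterion, one from a critically finite rational map and one from homoclinic tangencies.
\end{enumerate}
An explicit symmetric family in dimension two appears at the end.

\section{Dilations act on maps of $\CP{k}$}

\subsection{Sinks and lakes}

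A \emph{map} of $\CP{k}$ is a holomorphic self-map $f$ of degree $d\geq 2$. Its Fatou and Julia sets are $F_f$ and $J_f$. A \emph{sink} is a point of an attracting cycle. Distinct sinks lie in distinct Fatou components. The set of limit points of the orbit of $P$ is $\omega(P)$.

Call a Fatou component $\Omega$ a \emph{lake} if
$$\partial\Omega=J_f \qquad\text{and}\qquad f^{-p}(\Omega)=\Omega\quad\text{for some } p\geq 1.$$

We use three standard facts.
\begin{itemize}
\item[(F1)] A map is open and proper. Hence, if $\Omega$ is open and connected, each component of $f^{-1}(\Omega)$ maps onto $\Omega$.
\item[(F2)] If $U$ is a bounded domain in an affine chart and $f^q(\ol U)\subset U$, then the iterates of $f^q$ converge on $\ol U$ to a sink.
\item[(F3)] If holomorphic maps $\phi_n:U\to\CP{k}$ do not form a normal family, then their restrictions to suitable discs, after reparametrization, have a subsequence that converges to an \emph{entire curve}, that is, a nonconstant holomorphic map $\CC\to\CP{k}$. This is Brody's lemma \cite{brody}.
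\end{itemize}

\subsection{Coordinates}

Use coordinates $[x:z:y_2:\dots:y_k]$ and let
$$\Pi_j=\{y_{j+1}=\dots=y_k=0\}\simeq\CP{j},\qquad 1\leq j\leq k.$$
For $j\geq 2$, write a point of $\Pi_j$ as $[v:y]$ with $v\in\CC^j$ and $y=y_j$. Put
$$o=[0:1],\qquad \pi[v:y]=[v]\in\Pi_{j-1},\qquad D_t[v:y]=[v:ty].$$
The affine coordinate $u=v/y$ identifies $\Pi_j-\Pi_{j-1}$ with $\CC^j$. Let $B_j$ be its open unit ball. The set
$$N=\Pi_2-B_2$$
is a closed tube around the line $\Pi_1$.

A map $f$ of $\Pi_j$ is \emph{split} if $f^{-1}(\ol{B_j})$ is the disjoint union of the images of $\ol{B_j}$ under $d^j$ inverse branches $\tau_i$ that are holomorphic near $\ol{B_j}$ and satisfy
$$\|\tau_i\|\leq \tfrac12,\qquad \|D\tau_i\|\leq\tfrac12\qquad\text{on }\ol{B_j}.$$
A split map of $\Pi_2$ sends $N$ into its interior. All of its sinks lie in $N$, since a cycle contained in $B_2$ is repelling.

\begin{lemma}\label{lm:dilate}
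Let $g$ be a map of $\Pi_j$ under which $o$ has $d^j$ distinct preimages, none on $\Pi_{j-1}$. Then $D_t\circ g\circ D_t$ is split for small $t\neq 0$. As $t\to 0$, it converges to $\pi\circ g\circ\pi$ locally uniformly on $\Pi_j-\{o\}$. Both statements are uniform under small perturbations of $g$.
\end{lemma}

\begin{proof}
Let $\gamma_i$ be the inverse branches of $g$ near $o$. The required branches are $\tau_i(u)=t\,\gamma_i(tu)$. The convergence follows from $D_t\to\pi$.
\end{proof}

\section{Towers of maps}

Let $f_{j-1}$ be a map of $\Pi_{j-1}$ with homogeneous lift $F:\CC^j\to\CC^j$, and let $-c$ be a regular value of $F$. Lemma~\ref{lm:dilate} applies to $[F(v)+y^dc:y^d]$. For small $t$, the map
\begin{equation}\label{eq:susp}
f_j[v:y]=[F(v)+t^dy^dc:t^{d+1}y^d]
\end{equation}
is therefore split. Since $f_j(u)=t^{-d-1}(F(u)+t^dc)$, for small $t$ we also have
\begin{equation}\label{eq:double}
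\|f_j(u)\|\geq 2\|u\|\qquad\text{when }\|u\|\geq 1.
\end{equation}
Call such an $f_j$ a \emph{suspension} of $f_{j-1}$. It is a regular polynomial map in the sense of \cite{bj}. For related maps with an attracting line, see \cite{fs}.

A \emph{tower} over a split map $f_2$ of $\Pi_2$ is a map $f=f_k$ obtained from $f_2$ by successive suspensions. It has the same degree as $f_2$. For $2\leq j<k$, write points as $[W:Y]$ with $Y=(y_{j+1},\dots,y_k)$. By (\ref{eq:susp}),
\begin{equation}\label{eq:tower}
f[W:Y]=[F_j(W)+E_j(Y):\Gamma_j(Y)],
\end{equation}
where $F_j$ lifts $f_j$, the maps $E_j$ and $\Gamma_j$ are homogeneous of degree $d$, and $\Gamma_j$ vanishes only at $0$. Thus $\Pi_j$ is completely invariant. It is superattracting in the normal directions, so it attracts a neighborhood of itself uniformly. When $f_2$ is a suspension, these statements also hold for $j=1$.

We describe orbit segments by mixed boundary conditions, as is customary near a saddle. Let $\mathcal X$ and $\mathcal Y$ be closed balls. A map $(\kappa,\sigma)$ from $\mathcal X\times\mathcal Y$ to itself is \emph{admissible} if it is continuous, is holomorphic in the interior, and its increments satisfy
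$$
\|\delta\kappa\|\leq\tfrac23\|\delta x\|+\tfrac1{32}\|\delta y\|,
\qquad
\|\delta\sigma\|\leq\tfrac1{32}\bigl(\|\delta x\|+\|\delta y\|\bigr).
$$
Given admissible pairs $(\kappa_i,\sigma_i)$, a \emph{chain} is a sequence $(x_i,y_i)_{0\leq i\leq n}$ with
$$x_i=\kappa_i(x_{i+1},y_i),\qquad y_{i+1}=\sigma_i(x_{i+1},y_i).$$

\begin{lemma}\label{lm:chain}
There is a unique chain with prescribed $x_n$ and $y_0$. It depends holomorphically on these data and on holomorphic parameters. Two chains with the same $y_0$ satisfy
$$\|\delta x_0\|\leq(3/4)^n\,\|\delta x_n\|,$$
and two chains with the same $x_n$ satisfy
$$\|\delta y_n\|\leq 16^{-n}\,\|\delta y_0\|.$$
\end{lemma}

\begin{proof}
The estimates are in the appendix.
\end{proof}

The following criterion reduces the search for lakes to dimension two.

\begin{prop}\label{prop:criterion}
Let $f_2$ be a split map of $\Pi_2$. Let $a$ be a sink of period $p$ and $\Omega_2\subset\Pi_2$ its Fatou component. Suppose that
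\begin{enumerate}
\item[(i)] $f_2^{-p}(\Omega_2)=\Omega_2$,
\item[(ii)] $\Omega_2$ meets $B_2$,
\item[(iii)] $f_2(N)-\Omega_2$ contains no entire curve.
\end{enumerate}
Then, for any tower $f$ over $f_2$, the Fatou component $\Omega$ that contains $a$ is a lake. Moreover, $\omega(P)$ meets $N$ for every $P\in F_f$.
\end{prop}

\begin{proof}
By (\ref{eq:tower}), $a$ is a sink of $f$. The connected set $\Omega_2$ lies in its basin, so $\Omega_2\subset\Omega$. Since $\Pi_2$ is completely invariant, (i) gives $f^{-p}(a)\subset\Omega$. Each component of $f^{-p}(\Omega)$ is a Fatou component and, by (F1), contains a point of $f^{-p}(a)$. Hence $f^{-p}(\Omega)=\Omega$.

Lemma~\ref{lm:closure} below shows that a point $P$ with $\omega(P)\cap N=\emptyset$ lies in $\ol\Omega$. It does not lie in $\Omega$, because $a\in N$. So $P\in\partial\Omega\subset J_f$, which proves the last assertion.

It remains to show that a point $P\notin\ol\Omega$ belongs to $F_f$. In the notation of (\ref{eq:tower}) with $j=2$, let
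$$\mathcal N=\{[W:Y]\ :\ [W]\in N,\ \|Y\|\leq\rho\|W\|\}.$$
For small $\rho$, this is a compact neighborhood of $f_2(N)$ with $f(\mathcal N)\subset\mathcal N$. The set $A=\bigcap_n f^n(\mathcal N)$ lies in $N$ and satisfies $f(A)=A$. Thus $A\subset f_2(N)$.

Since $P\notin\ol\Omega$, the set $\omega(P)$ meets $N$, and so it meets $f_2(N)$. Consequently, $P$ has a neighborhood $U$ that is disjoint from $\Omega$ and is sent into $\mathcal N$ by an iterate. All the sets $f^{pn}(U)$ miss the open set $\Omega$. If the maps $f^{pn}|_U$ were not normal, (F3) would give an entire curve in
$$A-\Omega\subset f_2(N)-\Omega_2,$$
contrary to (iii). Therefore $P\in F_f$, and $J_f=\partial\Omega$.
\end{proof}

\begin{lemma}\label{lm:closure}
In the setting above, if $\omega(P)$ misses $N$, then $P\in\ol\Omega$.
\end{lemma}

\begin{proof}
Let $j\geq 2$ be least with $\omega(P)\subset\Pi_j$. We claim that $\omega(P)\subset B_j$ and that $\Omega$ meets $B_j$. For $j=2$, these are hypotheses. Suppose that $j>2$. If $\omega(P)$ had a point outside $B_j$, it would meet $\Pi_{j-1}$ by (\ref{eq:double}). The orbit of $P$ would then converge to $\Pi_{j-1}$, contrary to the choice of $j$. Next, $\Omega\cap\Pi_j$ is open in $\Pi_j$ and contains $a$, so it contains a point off $\Pi_{j-1}$. By (\ref{eq:double}), every backward orbit of that point eventually stays in $B_j$. Since $f^{-p}(\Omega)=\Omega$, the claim follows.

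Fix $b\in\Omega\cap B_j$. By invariance, $\omega(P)$ lies in $f_j^{-1}(B_j)$, where $\|u\|\leq\frac12$. Use coordinates $(u,s)$ with $s=Y/y_j$. (There is no $s$ when $j=k$.) Near $f_j^{-1}(\ol{B_j})$, formula (\ref{eq:tower}) gives
$$f(u,s)=(f_j(u),0)+O(\|s\|^2).$$
For each inverse branch $\tau$, the implicit function theorem provides $\kappa$ and $\sigma$ on $\ol{B_j}\times\{\|s\|\leq\rho\}$ with
$$
f(\kappa(u',s),s)=(u',\sigma(u',s)),\qquad
\kappa=\tau(u')+O(\|s\|^2),\qquad \sigma=O(\|s\|^2).
$$
For small $\rho$, these pairs are admissible and $\|\sigma\|\leq\|s\|/2$.

Since $f$ is open, we may replace $P$ by any $f^{pn}(P)$. So assume that its orbit is close enough to $\omega(P)$ that each step is described by one of these pairs. For $n$ a multiple of $p$, take the chain that uses the same first $n$ pairs and the same $s_0$, but has $u_n=b$. It is an orbit segment of $f$. Its last point tends to $(b,0)$ as $n\to\infty$, and so lies in $\Omega$ for large $n$. Its first point then lies in $\Omega$ too. By Lemma~\ref{lm:chain}, that point is within $2(3/4)^n$ of $P$.
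\end{proof}

\section{Fatou components as lakes: existence and number}

Here are the main results. Throughout, $k\geq 2$.

\begin{thm}\label{thm:infinite}
There is a map of $\CP{k}$ of degree two that has infinitely many lakes.
\end{thm}

\begin{thm}\label{thm:finite}
Let $m\geq 1$ and let $\nu$ be a permutation of $\{1,\dots,m\}$. There is a map $f$ of $\CP{k}$ that has exactly $m$ Fatou components $\Omega^1,\dots,\Omega^m$, with $f(\Omega^i)=\Omega^{\nu(i)}$. Each of them is a lake.
\end{thm}

A map with finitely many Fatou components permutes them, since it is surjective. Theorem~\ref{thm:finite} says that there is no other restriction. For the identity permutation, it gives $m$ completely invariant components.

\subsection{Infinitely many lakes}

On $\Pi_2$, write $y=y_2$ and consider
$$g_\mu=[x^2+\mu z^2+yz\,:\,z^2+y^2\,:\,xz].$$
For $\mu\neq\pm i$, the three forms have no common zero. The preimages of $o$ are the four points with $z=1$, $y=\pm i$, and $x^2=-\mu-y$. So Lemma~\ref{lm:dilate} applies to $f_\mu=D_t\circ g_\mu\circ D_t$. In the chart $z=1$,
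\begin{equation}\label{eq:family}
f_\mu(x,y)=\Bigl(\frac{x^2+\mu+ty}{1+t^2y^2},\ \frac{tx}{1+t^2y^2}\Bigr).
\end{equation}
At $t=0$, this formula reduces to $(h_\mu(x),0)$, where $h_\mu(x)=x^2+\mu$.

Let $\mu_0=-1.543\dots$ be the real root of $\mu^3+2\mu^2+2\mu+2$, and put $\alpha=-\mu_0^2-\mu_0=-0.839\dots$. The critical orbit of $h_{\mu_0}$ is
$$0\longmapsto\mu_0\longmapsto-\alpha\longmapsto\alpha\longmapsto\alpha.$$
Set
$$\Delta=\{|x-\alpha|\leq r\},\qquad R=\Delta\times\{|y|\leq 2\}.$$
The constants are chosen in this order: first $r$ is small, and then $(\mu,t)$ is confined to a small neighborhood of $(\mu_0,0)$.

For $(x,y)\in R$ and $x'\in\Delta$, the equation $f_\mu(x,y)=(x',y')$ is equivalent to
$$
x=\kappa(x',y):=-\sqrt{x'(1+t^2y^2)-\mu-ty},\qquad
y'=\sigma(x',y):=\frac{t\,\kappa(x',y)}{1+t^2y^2}.
$$
Since $\frac53<|2\alpha|<2$, we can arrange that $(\kappa,\sigma)$ is admissible on $R$, that
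\begin{equation}\label{eq:inside}
|\kappa-\alpha|\leq\tfrac23r,\qquad|\sigma|\leq 1,
\end{equation}
and that $f_\mu$ is $2$-Lipschitz on $R$ in the maximum norm.

The chains for this pair are exactly the orbit segments in $R$. For the segment with $x_n=w$ and $y_0=y$, write
$$x_0=\varphi_n(w,y),\qquad y_n=\psi_n(w,y).$$
Apply Lemma~\ref{lm:chain} to the first $n$ steps, and to the last $n$ steps, of longer segments. It gives uniform limits
$$\varphi_n(w,y)\longrightarrow\varphi(y),\qquad\psi_n(w,y)\longrightarrow\psi(w),$$
which are holomorphic in $\mu$ and $t$ as well. The curves $x=\varphi(y)$ and $y=\psi(x)$ consist of the points with a forward orbit, respectively a backward orbit, in $R$. They are the local stable and unstable manifolds of the saddle fixed point $\beta_\mu$ that continues $(\alpha,0)$.

A \emph{vertical graph} is a set $\{(\theta(y),y):|y|\leq 2\}$, where $\theta$ is continuous, is holomorphic for $|y|<2$, and takes values in $\Delta$. A sink of $f_\mu$ is \emph{tall} if its Fatou component contains a vertical graph. A tall sink stays tall under small changes of $\mu$. Indeed, a compact connected subset of the component that contains both the sink and the graph remains in the basin.

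Now take $t$ real. For $\ell\geq 1$, write $f_\mu^\ell=(X_\ell,Y_\ell)$ and
$$\Theta(w,\mu)=X_\ell(w,\psi(w))-\varphi\bigl(Y_\ell(w,\psi(w))\bigr).$$
We use this function where $w$ is interior to $\Delta$ and $|Y_\ell|<2$. Call a real $\mu$ a \emph{tangency parameter} if, for some $\ell$ and some real $w$,
\begin{equation}\label{eq:tangency}
\Theta=\Theta_w=0,\qquad\Theta_{ww}\,\Theta_\mu\neq 0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Lemma~\ref{lm:dense} below provides a small $t>0$ and an open interval $I$ near $\mu_0$ in which tangency parameters are dense. Let $O_m$ be the set of $\mu\in I$ for which $f_\mu$ has at least $m$ tall sinks. This set is open. We show by induction that it is dense, starting from $O_0=I$.

Any open interval in $O_m$ contains a tangency parameter $\mu_*$. Fix $m$ tall sinks of $f_{\mu_*}$. They lie off the compact graph $x=\varphi(y)$, whose points converge to the saddle. Lemma~\ref{lm:sink} gives parameters $\mu_n\to\mu_*$ with tall sinks that approach this graph. For large $n$, the new sink differs from the continuations of the $m$ given ones. So $\mu_n\in O_{m+1}$, which completes the induction.

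By Baire's theorem, there is a $\mu\in I$ for which $f_\mu$ has infinitely many tall sinks. By Lemma~\ref{lm:tall}, each satisfies the hypotheses of Proposition~\ref{prop:criterion}. Any tower over $f_\mu$ is then a quadratic map of $\CP{k}$ with infinitely many lakes.
\end{proof}

\begin{lemma}\label{lm:tall}
For small $r$ and for $(\mu,t)$ near $(\mu_0,0)$ with $t\neq 0$, every tall sink of $f_\mu$ satisfies conditions \textup{(i)--(iii)} of Proposition~\ref{prop:criterion}.
\end{lemma}

\begin{proof}
Let $\Omega_2$ be any Fatou component that contains a vertical graph $G=\{x=\theta(y)\}$. The restrictions on $r$, $\mu$, and $t$ below do not depend on $G$.

\emph{Condition} (i). It suffices to show that $f_\mu^{-1}(\Omega_2)$ is connected and contains a vertical graph. By induction, each $f_\mu^{-n}(\Omega_2)$ is then a single Fatou component. If $\Omega_2$ contains a sink of period $p$, so does $f_\mu^{-p}(\Omega_2)$, and the two components coincide.

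The pullback by $g_{\mu_0}$ of the line $\Lambda=\{x=\alpha z\}$ is the conic
$$x^2-\alpha^2z^2+yz-\alpha y^2=0.$$
It is smooth, since $1-4\alpha^3\neq 0$. Hence only finitely many points of $\Lambda$ are critical values, and the covering over the rest of $\Lambda$ is connected. Choose finitely many loops in the affine part of $\Lambda$ that avoid the critical values, have a common base point, and act transitively on its four preimages. Transitivity persists under small perturbations of the based loops and of $g_{\mu_0}$. For small $t$, the curve
$$D_t^{-1}(G)=\{(\theta(ty),y):|y|\leq 2/|t|\}$$
contains based loops within distance $r$ of the chosen ones. So the four $f_\mu$-preimages of some point of $G$ are joined by paths in $f_\mu^{-1}(G)$. By (F1), $f_\mu^{-1}(\Omega_2)$ is connected.

Cauchy's estimate gives $|\theta'|\leq r$ on $|y|\leq 1$. By (\ref{eq:inside}), the map $x'\mapsto\theta(\sigma(x',y))$ is a contraction of $\Delta$ for each $|y|\leq 2$. If $x'(y)$ is its fixed point, then $x=\kappa(x'(y),y)$ is a vertical graph in $f_\mu^{-1}(G)$.

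\emph{Condition} (ii). The point $[\theta(2):1:2]$ of $G$ lies in $B_2$, since $|\theta(2)|^2+1<4$.

\emph{Condition} (iii). Fix a neighborhood $\mathcal U$ of $\Pi_1$ whose points over $|x-\alpha|\leq 2$ have $|y|<1$. By Lemma~\ref{lm:dilate}, $f_\mu(N)\subset\mathcal U$ for small $t$. The function
$$\Phi_0=\log\frac{\|(x,z,y)\|}{|x-\alpha z|}$$
is smooth and strictly plurisubharmonic off $\Lambda$. We move its pole from $\Lambda$ to $G$. Fix a smooth function $\chi(x)$ that equals $1$ near $|x-\alpha|\leq 1$ and has support in $|x-\alpha|<2$. Put
$$\Phi=\Phi_0-\chi(x)\log\Bigl|\frac{x-\theta(y)}{x-\alpha}\Bigr|.$$
Where $\chi=1$, this is $\log\|(x,1,y)\|-\log|x-\theta(y)|$, which is smooth and strictly plurisubharmonic off $G$. Where $1\leq|x-\alpha|\leq 2$ and $|y|\leq 1$, the correction to $\Phi_0$ has $C^2$ norm $O(r)$ by Cauchy's estimates. For small $r$, then, $\Phi$ is smooth and strictly plurisubharmonic on $\mathcal U-G$.

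The set $f_\mu(N)-\Omega_2$ is a compact subset of $\mathcal U-G$. Along an entire curve in it, $\Phi$ would be bounded and subharmonic, hence constant. This contradicts strict plurisubharmonicity.
\end{proof}

The next lemma rests on Newhouse's theorem \cite{newhouse} in its form for one-parameter families. (See \cite{robinson}, \cite{gts}, and \cite{pt}, Chapter 6.)

\begin{citedThm}[Newhouse]
Suppose that a smooth one-parameter family of surface diffeomorphisms has a saddle fixed point whose Jacobian has modulus less than one. Suppose that at $\mu_1$ the saddle has a quadratic homoclinic tangency that the family unfolds generically. Then, arbitrarily near $\mu_1$, there are open intervals that contain a dense set of parameters at which the continuation of the saddle again has a generically unfolded quadratic homoclinic tangency.
\end{citedThm}

\begin{lemma}\label{lm:dense}
Given a neighborhood of $\mu_0$, for every small $t>0$ it contains an open real interval in which tangency parameters are dense.
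\end{lemma}

\begin{proof}
At $t=0$ we have $\Theta=h_\mu^\ell(w)-\alpha_\mu$, where $\alpha_\mu$ is the fixed point that continues $\alpha$. The branch $x\mapsto-\sqrt{x-\mu_0}$ is a contraction of $[-1.25,0]$ with fixed point $\alpha$. For some $j$, its $j$th iterate takes $0$ to a point $w_0$ interior to $\Delta$. Let $\ell=j+3$. The orbit of $w_0$ passes through $0$ exactly once and reaches $\alpha$ at time $\ell$. So $\Theta=\Theta_w=0$ and $\Theta_{ww}\neq 0$ at $(w_0,\mu_0)$. At the same point,
$$
\Theta_\mu=\frac{d}{d\mu}\bigl((\mu^2+\mu)^2-\alpha_\mu^2\bigr)
=-2\alpha\Bigl(2\mu_0+1+\frac1{1-2\alpha}\Bigr)\neq 0.
$$
The implicit function theorem, applied to $(\Theta,\Theta_w)$, gives a tangency parameter $\mu_1(t)$ that tends to $\mu_0$ as $t\to 0$.

For real $(\mu,t)$ near $(\mu_0,0)$, the map (\ref{eq:family}) sends the real rectangle $Q=[-1.7,1.7]\times[-1,1]$ into its interior. It is an embedding of $Q$ when $t>0$. To see this, use the coordinates $s=ty$ and $\xi=x/(1+s^2)$, in which
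$$x'=\xi^2(1+s^2)+\frac{\mu+s}{1+s^2},\qquad y'=t\xi,\qquad\frac{\partial x'}{\partial s}=1+O(t).$$
Fix $t$ and extend these embeddings to a smooth family of diffeomorphisms of the sphere. The real unstable manifold of $\beta_\mu$ stays in $Q$, so all homoclinic orbits of $\beta_\mu$ are orbits of $f_\mu$. The Jacobian at $\beta_\mu$ is $O(t^2)$.

Every homoclinic orbit passes from the local unstable manifold to the local stable manifold. Condition (\ref{eq:tangency}) says exactly that such an orbit is a quadratic tangency that unfolds generically. Newhouse's theorem at $\mu_1(t)$ completes the proof.
\end{proof}

That a tangency creates sinks is classical (\cite{pt}, and \cite{gavosto} in the complex setting). We need to know that the new component contains a complex graph of full height.

\begin{lemma}\label{lm:sink}
Let $\mu_*$ be a tangency parameter. There are real $\mu_n\to\mu_*$ and tall sinks of $f_{\mu_n}$ whose distance to the stable graph $x=\varphi(y)$ of $f_{\mu_*}$ tends to $0$.
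\end{lemma}

\begin{proof}
Let $\ell$ and $w_*$ be as in (\ref{eq:tangency}). For $w,w'$ near $w_*$, $\mu$ near $\mu_*$, $|y|\leq 2$, and large $n$, put
$$\Theta_n(w,w',y,\mu)=X_\ell(w,\psi_n(w,y))-\varphi_n\bigl(w',Y_\ell(w,\psi_n(w,y))\bigr).$$
These holomorphic functions converge uniformly to $\Theta(w,\mu)$. The zero of $(\Theta,\Theta_w)$ at $(w_*,\mu_*)$ is simple. Hence the system
$$\Theta_n(w,w,0,\mu)=(\partial_1\Theta_n)(w,w,0,\mu)=0$$
has a unique nearby solution $(w_n,\mu_n)$. It tends to $(w_*,\mu_*)$, and it is real by uniqueness.

Fix $\mu=\mu_n$ and let
$$V=\{(\varphi_n(w,y),y)\ :\ |w-w_n|\leq 4^{-n},\ |y|\leq 2\}.$$
This is an embedded closed bidisc, since $w$ is the first coordinate of the $n$th iterate. Take the point of $V$ with parameters $(w,y)$, and let $(X,Y)$ be its image under $f_\mu^{n+\ell}$. Then $|Y|\leq c$ for a constant $c<2$. Lemma~\ref{lm:chain} gives $|\psi_n(w,y)-\psi_n(w,0)|\leq 2\cdot 16^{-n}$. Together with Taylor's formula at $w_n$, this yields
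$$|X-\varphi_n(w_n,Y)|=|\Theta_n(w,w_n,y,\mu_n)|\leq C\,16^{-n}.$$
By Cauchy's estimates, $C$ is independent of $n$.

By (\ref{eq:inside}), the point $(\varphi_n(w_n,Y),Y)$ and its first $n$ iterates lie in a compact subset of the interior of $R$ that does not depend on $n$. Recall that $f_\mu$ is $2$-Lipschitz on $R$. So, for large $n$, the first $n$ iterates of $(X,Y)$ stay within $C\,8^{-n}$ of those points, and remain in $R$. It follows that $X=\varphi_n(w',Y)$ with
$$|w'-w_n|\leq C\,8^{-n}<4^{-n}.$$
Thus $f_\mu^{n+\ell}$ sends $V$ into its interior. By (F2), $V$ contains a sink and lies in the Fatou component of that sink. The sink is tall because $V$ contains the vertical graph $w=w_n$. Finally, $V$ approaches the stable graph because $\varphi_n\to\varphi$.
\end{proof}

\subsection{Finitely many lakes}

Here the tower begins on the line $\Pi_1$. As with the critically finite maps of \cite{crass}, we study the Fatou set by descending through invariant linear spaces to a line.

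\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Lemma~\ref{lm:seed} below provides a hyperbolic rational map $h$ of $\Pi_1$ and disjoint closed discs $\Delta_i$ with $h(\Delta_i)\subset\operatorname{int}\Delta_{\nu(i)}$. The only sinks of $h$ are points $a_i\in\Delta_i$, one in each disc. Let $f_2$ be a suspension of $h$ and put
$$V_i=N\cap\pi^{-1}(\Delta_i).$$
By Lemma~\ref{lm:dilate}, we can take $t$ so small that $f_2(V_i)\subset\operatorname{int}V_{\nu(i)}$ for all $i$. By (F2), $V_i$ lies in the Fatou component $\Omega_2^i$ of $a_i$.

We check the hypotheses of Proposition~\ref{prop:criterion}. Let $\Lambda$ be the line through $o$ and $a_{\nu(i)}$. The set $f_2^{-1}(\Lambda)$ is a projective plane curve and so is connected. It is the union of
$$Z=f_2^{-1}(\Lambda\cap N)$$
and the disjoint closed discs $\tau(\Lambda\cap\ol{B_2})$, where $\tau$ runs over the inverse branches. Each disc meets $Z$ exactly in its boundary circle. A separation of $Z$ would give a separation of the curve, on adjoining each disc to the side that contains its circle. Hence $Z$ is connected.

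Since $\Lambda\cap N\subset V_{\nu(i)}$, the set $Z$ lies in the Fatou set. It contains every preimage of $a_{\nu(i)}$, including $a_i$. By (F1),
$$f_2^{-1}(\Omega_2^{\nu(i)})=\Omega_2^i,$$
which gives (i). Condition (ii) holds because $\Omega_2^i$ is open and $V_i$ meets $\partial B_2$. For (iii), consider a holomorphic map $\CC\to N-V_i$. Its projection to $\Pi_1$ omits $\Delta_i$ and so is constant. The map then takes values in a disc and is itself constant.

Let $f$ be a tower over $f_2$. Each $a_i$ lies in a lake $\Omega^i$, and $f(\Omega^i)=\Omega^{\nu(i)}$. It remains to show that every $P\in F_f$ lies in one of these lakes. By Proposition~\ref{prop:criterion}, $\omega(P)$ meets $N$. By (\ref{eq:double}), it meets $\Pi_1$. Since $\Pi_1$ attracts a neighborhood of itself, $\omega(P)\subset\Pi_1$. If $\omega(P)$ meets $F_h$, then $P$ is attracted to the cycle of some $a_i$. In that case $P$ lies in $\bigcup\Omega^i$, as this union is completely invariant.

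Suppose instead that $\omega(P)\subset J_h$. Choose $q$ with $\|Dh^q\|>3$ on $J_h$ in the Fubini--Study metric. For a tangent vector $\xi$ at a point near $\Pi_1$, let $|\xi|_1$ be the length of its image under the projection to $[x:z]$. At points of $J_h$, formula (\ref{eq:tower}) shows that
$$\|Df^q\xi\|=|Df^q\xi|_1\geq 3\,|\xi|_1.$$
By continuity, near $J_h$ the derivative $Df^q$ preserves the cone $\|\xi\|\leq 2|\xi|_1$ and at least doubles $|\xi|_1$ on it. So the derivatives of the iterates are unbounded at some forward image of $P$. This contradicts $P\in F_f$.
\end{proof}

\begin{lemma}\label{lm:seed}
For each permutation $\nu$, there are a map $h$ and discs $\Delta_i$ as above.
\end{lemma}

\begin{proof}
For $m=1$, take $h=x^2+1$ and $\Delta_1=\{|x|\geq 2\}\cup\{\infty\}$. For $m\geq 2$, start with Halley's map for $x^m-1$:
$$
\eta(x)=x\,\frac{(m-1)x^m+m+1}{(m+1)x^m+m-1},\qquad
\eta'(x)=\frac{(m^2-1)(x^m-1)^2}{\bigl((m+1)x^m+m-1\bigr)^2}.
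$$
(The case $m=3$ is the one-dimensional map of \cite{crass}.) The $m$th roots of unity $\zeta_i$ are fixed and doubly critical. Since $\eta$ has degree $m+1$, there are no other critical points. So the basins of the $\zeta_i$ have a dense open union.

Choose closed discs $\Delta_i$ centered at the $\zeta_i$ and contained in the respective basins. Choose a polynomial $S$ with $S(\zeta_i)=\zeta_{\nu(i)}$. After composing it with a M\"obius map near the identity, we may assume that the critical values of $S$ lie in the basins and that $S(\zeta_i)\in\operatorname{int}\Delta_{\nu(i)}$.

For large $n$, the map $h=S\circ\eta^n$ sends $\Delta_i$ into the interior of $\Delta_{\nu(i)}$, so each disc contains exactly one sink. The critical values of $h$ are those of $S$ together with the $S(\zeta_i)$. For large $n$, the map $h$ sends this fixed finite set into $\bigcup\Delta_i$. Thus $h$ is hyperbolic. It has no other sinks, since every attracting cycle attracts a critical point.
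\end{proof}

\section{Lakes in two dimensions}

\subsection{A symmetric family}

For the identity permutation and $m\geq 2$, we can take $h=\eta$ and $c=(0,1)$, since $0$ is not a critical value of $\eta$. The suspension is
\begin{align*}
[x:z:y]\longmapsto\bigl[\,&x\,((m-1)x^m+(m+1)z^m)\ :\\
&z\,((m+1)x^m+(m-1)z^m)+t^{m+1}y^{m+1}\ :\ t^{m+2}y^{m+1}\bigr].
\end{align*}
It commutes with the isometry $x\mapsto e^{2\pi i/m}x$, which permutes the sinks cyclically. For small $t\neq 0$, its Fatou set consists of $m$ congruent, completely invariant domains. Their common boundary is the rest of $\CP{2}$.

On the line $y=0$, the map is Halley's method. For $m\geq 3$, that method has infinitely many Fatou components. All the components that belong to one root are joined in the plane by paths that leave the line.

\subsection{A question on invariance}

Every lake constructed here is completely invariant under an iterate. Can a Fatou component of a map of $\CP{k}$ have the Julia set as its boundary without this property? Our method does not decide this, since it derives the equality of boundaries from complete invariance.

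\appendix
\section*{Appendix: Estimates for chains}

\begin{proof}[Proof of Lemma~\ref{lm:chain}]
With $x_n$ and $y_0$ fixed, the chain equations define a self-map of $\mathcal X^n\times\mathcal Y^n$. Its Lipschitz constant in the maximum norm is at most $\frac23+\frac1{32}<1$. This gives existence, uniqueness, and holomorphic dependence.

For two chains, put $\xi_i=\|\delta x_i\|$ and $\eta_i=\|\delta y_i\|$. Then
$$\xi_i\leq\tfrac23\,\xi_{i+1}+\tfrac1{32}\,\eta_i,\qquad
\eta_{i+1}\leq\tfrac1{32}\,(\xi_{i+1}+\eta_i).$$
If $\eta_i\leq\xi_i$, the first inequality gives $\xi_i\leq\frac{64}{93}\xi_{i+1}\leq\frac34\xi_{i+1}$. The second then gives $\eta_{i+1}\leq\xi_{i+1}$. When $\eta_0=0$, forward induction yields $\xi_0\leq(3/4)^n\xi_n$.

If $\xi_{i+1}\leq\eta_{i+1}$, the second inequality gives $\eta_{i+1}\leq\eta_i/31$. The first then gives $\xi_i\leq\eta_i$. When $\xi_n=0$, backward induction yields $\eta_n\leq 31^{-n}\eta_0\leq 16^{-n}\eta_0$.
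\end{proof}

\end{document}
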